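\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=28mm]{geometry}
\usepackage{microtype,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Rm}{Rm}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cJ}{\mathcal J}
\newcommand{\rr}{\mathsf r}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\allowdisplaybreaks[2]
\setlist{nosep}
\title{Type II ancient Yamabe flows with prescribed backward blow-up sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that a conformal class on a closed connected manifold of dimension $n\ge3$ contains a Type~II ancient solution of the Yamabe flow if and only if its Yamabe constant is positive. In that case every nonempty closed set is the backward blow-up set of such a solution; on the round sphere we require at least three points. No symmetry, nondegeneracy or restriction on the dimension is needed. For a finite set, the rate of concentration at each point is determined by the first nonzero homogeneous term of the metric in conformal normal coordinates, or by the masses and the Green function if no such term has degree at most $(n-2)/2$.
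\end{abstract}

\section{Introduction}

Let $(M^n,g)$ be a smooth closed connected Riemannian manifold, $n\ge3$. A solution $g(t)\in[g]$ of the Yamabe flow $\partial_tg(t)=-R_{g(t)}\,g(t)$ is \emph{ancient} if it exists for all $t\le t_0$. It is of \emph{Type~I} if $|t|\max_M|\Rm_{g(t)}|$ stays bounded as $t\to-\infty$, and of \emph{Type~II} otherwise. Write
$$
g(t)=n(n-1)|t|\,u^{4/(n-2)}g,\qquad t=-e^{-\nu s},\qquad \nu=\frac{n(n-2)}{n+2}.
$$
The flow then becomes
\begin{equation}\label{eq:flow}
\partial_s\big(u^{\frac{n+2}{n-2}}\big)=\Delta_gu-\frac{n-2}{4(n-1)}R_gu+\frac{n(n-2)}4u^{\frac{n+2}{n-2}},
\end{equation}
and the solution is of Type~II exactly when the curvature of $u^{4/(n-2)}g$ is unbounded as $s\to-\infty$. Its \emph{backward blow-up set} is the closed set of points $x$ for which $u(x_l,s_l)\to\infty$ along some sequences $x_l\to x$ and $s_l\to-\infty$. We study two questions. Which conformal classes contain Type~II ancient solutions? Which sets occur as their backward blow-up sets?

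The flow was introduced by Hamilton. Its behavior in forward time was determined by Chow \cite{Chow}, Ye \cite{Ye}, Schwetlick and Struwe \cite{SS} and Brendle \cite{Br05,Br07}: given the positive mass theorem, the normalized flow converges from all initial data. Concentration in forward time can occur if the scalar curvature term is replaced by another potential; see Kim and Musso \cite{KM} and Chen and Ma \cite{CMflow}.

On the two-sphere, Daskalopoulos, Hamilton and Sesum \cite{DHS} showed that the only ancient solutions are the shrinking spheres and the King--Rosenau solutions. In higher dimensions, Daskalopoulos, del Pino, King and Sesum \cite{DPKS} found families of Type~I solutions. The first compact Type~II solutions are the rotationally symmetric towers of spheres of Daskalopoulos, del Pino and Sesum \cite{DPS}. Chen, Kim and Musso \cite{CKM} recently broke the rotational symmetry, with bubbles that concentrate at the vertices of coaxial regular polygons. As far as we know, all earlier compact Type~II examples lie in the round conformal class or in its finite quotients.

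Our starting point is an elliptic construction. Chen and Ma \cite{CM} obtain complete metrics of constant positive scalar curvature on finitely punctured manifolds by attaching Delaunay ends to a small sum of Green functions. They observe that at a \emph{fixed} point only one homogeneous term of the metric matters, and that this term lowers the action of a bubble in every dimension. If no term of low degree is present, the mass does the same. The interactions between different degrees, which destroy compactness for $n\ge25$ \cite{KMS,Br08,BM}, never enter. In \cite{CM} the resulting force on a bubble is balanced by the flux of a Delaunay end. Here we leave it unbalanced and let it drive the flow.

\begin{theorem}\label{thm:main}
Let $(M^n,g)$ be a smooth closed connected Riemannian manifold with $n\ge3$ and $Y(M,[g])>0$, and let $\Lambda\subset M$ be any nonempty closed set. If $(M,[g])$ is the round conformal sphere, assume that $\Lambda$ has at least three points. Then $[g]$ contains a smooth Type~II ancient solution of the Yamabe flow whose backward blow-up set is $\Lambda$.

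If $\Lambda=\{p_1,\ldots,p_k\}$ is finite, then as $t\to-\infty$ the function $u$ differs by $o(1)$ in $L^{2n/(n-2)}$ from a sum of $k$ standard bubbles. The $j$th bubble has width $\lambda_j$ and is centered within $O(\lambda_j)$ of $p_j$, where
$$
\lambda_j\asymp\begin{cases}
(\log|t|)^{-1/(2d_j)},&d_j<\frac{n-2}2,\\
(\log|t|\,\log\log|t|)^{-1/(n-2)},&d_j=\frac{n-2}2,\\
(\log|t|)^{-1/(n-2)},&d_j>\frac{n-2}2.
\end{cases}
$$
Here $d_j\in[2,\infty]$ is the order to which the metric agrees with the flat metric in the chart \eqref{eq:chart} at $p_j$.
\end{theorem}

The hypothesis on $Y(M,[g])$ is necessary. A flow starting at time $t_1$ satisfies $R\ge-1/(t-t_1)$, so an ancient solution has $R\ge0$. Hence there is none if $Y<0$, and every ancient solution is static if $Y=0$. On the round sphere, sets of two points are realized by the solution of \cite{DPS} after a M\"obius transformation. We make no claim about a single point of the round sphere. The theorem allows Cantor sets, submanifolds of any dimension, and $\Lambda=M$.

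The proof regards \eqref{eq:flow} as a gradient flow in $H^{-1}$, a structure that goes back to Brezis \cite{Brezis}. We need no pointwise estimate for the linearized flow. The bubble parameters obey a finite-dimensional gradient system, up to an error controlled by the dissipation, and the dissipation has small integral in time. Three ingredients of this system come from \cite{CM}: the sign of the homogeneous coefficient, its decay in the center variable, and the convexity of the function that couples the masses. They confine the centers in forward time and the widths in backward time. The unstable parameters are then fixed by a degree argument, a variant of the shooting method for multi-solitons in \cite{CMM}.

An infinite set requires infinitely many bubbles, while a smooth metric has only finitely many. We therefore give the $j$th bubble slightly too small an amplitude, so that it shrinks away at a prescribed time $T_j$, with $T_j\to-\infty$. The spectral gap that controls the remainder only improves as an amplitude decreases, so a single estimate covers these disappearances.

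Section~\ref{sec:charts} fixes the charts and recalls the mass. Section~\ref{sec:flow} collects estimates for the flow. The homogeneous quadratic form is studied in Section~\ref{sec:form}, and the force on a bubble is computed in Section~\ref{sec:force}. Section~\ref{sec:mod} derives the equations for the parameters. In Section~\ref{sec:shoot} we solve the shooting problem and prove Theorem~\ref{thm:main}.

\section{Normal charts and the mass}\label{sec:charts}

We use the notation of \cite{CM}:
$$
m=n-2,\quad a=\frac m2,\quad p=\frac{n+2}{n-2},\quad c=\frac m{4(n-1)},\quad Q=a(a+1),\quad\omega=|\Sph^{n-1}|,
$$
and $P=-\Delta_g+cR_g$. Since $Y(M,[g])>0$, the operator $P$ is coercive and has a positive Green function. Let $PG_j=m\omega\delta_{p_j}$. We set
$$
\|v\|^2=\int vPv,\qquad \ip f{f'}=\int fP^{-1}f',\qquad\|f\|_{-1}^2=\ip ff,
$$
and write $|v|_r$ for the $L^r$ norm. On $\R^n$ we put $\|v\|=|\nabla v|_2$. Fix a radial cutoff $\chi$ that equals one for $|x|\le1$ and zero for $|x|\ge2$, and let $\chi_r(x)=\chi(x/r)$.

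At a point $p_j$, take conformal normal coordinates of order $N=2n$ \cite{LP} and divide the metric by the $n$th root of its determinant. On a ball $|x|<4r_j$ this gives $g=\Omega^2\gamma$ with $\Omega(0)=1$ and
\begin{equation}\label{eq:chart}
\gamma=e^h,\qquad\tr h=0,\qquad h=O(|x|^2),\qquad hx=O(|x|^{N+2}).
\end{equation}
These bounds may be differentiated. In the chart a function $v$ is represented by $\Omega^av$. Then $P$ becomes $P_\gamma=-\partial_i\gamma^{il}\partial_l+cR_\gamma$, and conformally invariant integrals are taken with $dx$. Since $\det\gamma=1$,
\begin{equation}\label{eq:R}
R_\gamma=-\partial_i\partial_l\gamma^{il}+\mathcal Q(h)(\partial h,\partial h),
\end{equation}
where $\mathcal Q(h)$ is a quadratic form depending smoothly on $h$.

Let $d_j$ be the order of vanishing of $h$ at the origin. We call $p_j$ a \emph{curvature point} if $d_j\le a$. The leading term $H_j$ of $h$ is then a nonzero homogeneous polynomial tensor with $H_jx=0$ and $\tr H_j=0$. Otherwise $p_j$ is a \emph{mass point}, and $h=O(|x|^q)$ with $q=\max\{2,\lfloor a\rfloor+1\}>a$. Define
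$$
\kappa_j(\lambda)^2=\begin{cases}\lambda^{2d_j},&d_j<a,\\ \lambda^m\log(1/\lambda),&d_j=a,\\ \lambda^m,&d_j>a.\end{cases}
$$

At a mass point, \eqref{eq:chart} gives $x_i\partial_lh_{il}=O(|x|^{N+1})$. By the divergence theorem, the linear part of \eqref{eq:R} has spherical mean $O(|x|^{N-1})$. Denoting spherical means by a bar, we obtain
\begin{equation}\label{eq:means}
P_\gamma|x|^{-m}=cR_\gamma|x|^{-m}+O(|x|^{N-m-1}),\qquad
\overline{R_\gamma}=O(|x|^{2q-2}+|x|^{N-1}).
\end{equation}
The same estimates hold, uniformly in $\eps$, for the metric $\exp((1-\chi_\eps)h)$.

\begin{lemma}\label{lem:mass}
At a mass point, $\rr=G_j-|x|^{-m}$ satisfies
$$
|\rr|+|x||\nabla\rr|\le C\big(|x|^{q-m}+|\log|x||\big),\qquad
\bar\rr\to\mathfrak a_j,\qquad|x|\bar\rr\,'\to0\quad(x\to0).
$$
The number $\mathfrak a_j$ is zero if $(M,[g])$ is the round sphere, and positive otherwise.
\end{lemma}

This is \cite[Lemma~2.1]{CM}, together with the first estimate in its proof. The metric used there differs from $\gamma$ by a factor $1+O(|x|^{N+1})$. The asymptotics follow from \eqref{eq:means}, and $2\mathfrak a_j$ is the ADM mass of the scalar flat metric $G_j^{4/m}g$. The sign is the positive mass theorem: a complete asymptotically flat manifold with nonnegative integrable scalar curvature, and decay of order greater than $a$, has positive mass unless it is Euclidean. See \cite{SY,Witten}, and \cite[Theorem~1.1]{KWW} for all dimensions.

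For mass points $p_j\ne p_l$ we put $\mathsf M_{jj}=\mathfrak a_j$ and $\mathsf M_{jl}=G_l(p_j)>0$. The matrix $\mathsf M$ is symmetric.

\section{The rescaled flow and its local estimates}\label{sec:flow}

All solutions below are smooth and positive. Equation \eqref{eq:flow} reads
$$
\partial_su^p=-f,\qquad f:=Pu-Qu^p.
$$
For two solutions we have
\begin{equation}\label{eq:contraction}
\frac12\frac d{ds}\|u^p-\tilde u^p\|_{-1}^2=-\int(u^p-\tilde u^p)(u-\tilde u)+Q\|u^p-\tilde u^p\|_{-1}^2.
\end{equation}
Thus $u^p$ depends continuously in $H^{-1}$ on its initial value. Taking $\tilde u$ to be a time translate of $u$ shows that $e^{-Qs}\|f\|_{-1}$ is nonincreasing. Moreover,
\begin{equation}\label{eq:J}
\cJ(u)=\frac p{p+1}\int u^{p+1}-\frac Q2\|u^p\|_{-1}^2
\qquad\text{satisfies}\qquad\frac d{ds}\cJ(u)=-\|f\|_{-1}^2.
\end{equation}
The functional $\cJ$ is uniformly continuous on bounded subsets of $L^{p+1}$.

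\begin{lemma}\label{lem:H1}
If $\|u^p\|_{-1}\le L$ on $[s-2,s]$, then $\|f(s)\|_{-1}+\|u(s)\|\le C(L)$.
\end{lemma}

\begin{proof}
Identity \eqref{eq:contraction} with $\tilde u=0$ bounds $\iint u^{p+1}$. Hence $\cJ\le C$ at some time in $[s-2,s-1]$. Since $\cJ\ge-QL^2/2$, we get $\int_{s-1}^s\|f\|_{-1}^2\le C$. The monotonicity of $e^{-Qs}\|f\|_{-1}$ bounds $f(s)$, and $Pu=Qu^p+f$.
\end{proof}

\begin{lemma}\label{lem:eps}
There is $\eps_0>0$ such that, for small $r$, the bound $\int_{s-1}^s\int_{B_{2r}(x)}u^{p+1}\le\eps_0$ implies $u(x,s)\le2r^{-a}$.
\end{lemma}

\begin{proof}
We use De Giorgi's iteration. Replacing $u$ by $r^au$ and $g$ by $r^{-2}g$, we may assume that $r=1$. Let $w_i=(u-2+2^{-i})_+$, let $\mathcal C_i=B_{1+2^{-i}}(x)\times[s-\frac12-2^{-i-1},s]$, and put $X_i=\iint_{\mathcal C_i}w_i^{p+1}$. Test the equation with $\eta^2w_{i+1}$, where $\eta$ equals one on $\mathcal C_{i+1}$ and vanishes on the parabolic boundary of $\mathcal C_i$.

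The time derivative produces the primitive of $pu^{p-1}w_{i+1}$ that vanishes for small $u$. It lies between $\frac p{p+1}w_{i+1}^{p+1}$ and $u^{p+1}1_{\{w_{i+1}>0\}}$. Where $w_{i+1}>0$ we have $1\le u\le2^{i+3}w_i$. The Sobolev inequality therefore gives
$$
\sup_{s'}\int\eta^2w_{i+1}^{p+1}+\int|\eta w_{i+1}|_{p+1}^2\,ds'\le C^{i+1}X_i.
$$
It follows that $X_{i+1}\le(C^{i+1}X_i)^{1+2/n}$. Thus $X_i\to0$ if $X_0$ is small.
\end{proof}

\begin{lemma}\label{lem:compact}
A solution with smooth positive initial data continues as long as $\int u^{p+1}$ stays bounded away from zero. A family of solutions on $[s'-2,s'']$ with $u\le C$ and $\int u^{p+1}\ge C^{-1}$ is precompact in $C^\infty(M\times[s',s''])$, and its limits are positive.
\end{lemma}

\begin{proof}
The bound $R\ge-1/(t-t_1)$ shows that, one unit of $s$ after the initial time, the scalar curvature of $u^{4/m}g$ has a universal lower bound. If $u\le C$, this gives $-\Delta u+C'u\ge0$. The weak Harnack inequality on $M$ yields $\min u\ge C^{-1}\int u$. The equation is then uniformly parabolic, and the Krylov--Safonov and Schauder estimates apply. This proves the second assertion. For the first, the maximum principle bounds $u$ from above and the scalar curvature from below on finite intervals, and the same argument applies.
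\end{proof}

\section{The quadratic form of a homogeneous term}\label{sec:form}

For $z=(\lambda,\xi)\in(0,\infty)\times\R^n$ put
$$
\langle x\rangle=(\lambda^2+|x-\xi|^2)^{1/2},\qquad B=B_z=(2\lambda)^a\langle x\rangle^{-m},\qquad\zeta=\xi/\lambda.
$$
Let $D_0=\lambda\partial_\lambda$, $D_\alpha=\lambda\partial_{\xi_\alpha}$ for $1\le\alpha\le n$, and $Z_\alpha=D_\alpha B$ for $0\le\alpha\le n$. On the sphere $(\R^n,B^{4/m}dx^2)$, the functions $Z_\alpha/B$ are $a$ times the coordinate functions. Hence $\int\nabla Z_\alpha\cdot\nabla Z_\beta=\Gamma\delta_{\alpha\beta}$ with $\Gamma>0$. The conformal Laplacian of the sphere has eigenvalues $(a+i)(a+i+1)$, $i\ge0$. Consequently the form
$$
\cL(\varphi,\psi)=\int\nabla\varphi\cdot\nabla\psi-pQB^{p-1}\varphi\psi
$$
on $\dot H^1(\R^n)$ has kernel spanned by the $Z_\alpha$ and is invertible on their orthogonal complement. Also
\begin{equation}\label{eq:gap}
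pQ\int B^{p-1}\psi^2\le\frac{a+1}{a+3}\|\psi\|^2\qquad\text{if }\psi\perp B,Z_0,\ldots,Z_n.
\end{equation}

For a smooth compactly supported trace-free symmetric tensor $h$, let $q_h(v,w)=\int vP_{e^h}w$. Write its Taylor expansion in $h$ as $q_0+q_h'+\frac12q_h''+\cdots$, and set
$$
\|h\|_*^2=\int\big(|\nabla h|^2+\langle x\rangle^{-2}|h|^2\big)B^2,\qquad
[h]=\sup\big(|h|+\langle x\rangle|\nabla h|\big).
$$
By \eqref{eq:R} and one integration by parts, $q_h$ involves only first derivatives of $h$. Suppose that $[h]\le C$, and let $b,b'$ be among $B,Z_0,\ldots,Z_n$. Hardy's inequality gives
\begin{equation}\label{eq:qbounds}
\begin{aligned}
|(q_h-q_0)(v,w)|&\le C[h]\|v\|\|w\|,&
|(q_h-q_0)(b,w)|&\le C\|h\|_*\|w\|,\\
|(q_h-q_0-q_h')(b,w)|&\le C[h]\|h\|_*\|w\|,&
|(q_h-q_0-q_h')(b,b')|&\le C\|h\|_*^2.
\end{aligned}
\end{equation}
If $\frac12q_h''$ is also subtracted, the last bound gains a factor $[h]$.

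We have $q_h'(B,B)=\int h_{il}\{(2c-1)\partial_iB\,\partial_lB+2cB\,\partial_i\partial_lB\}$. The tensor in braces is pure trace, because $2c(2a+1)=a$. Differentiating in $z$, we obtain
\begin{equation}\label{eq:cancel}
q_h'(B,B)=q_h'(B,Z_\alpha)=0.
\end{equation}
The equation $\cL(\varphi,\cdot)=-q_h'(B,\cdot)$ is therefore solvable. We call its solutions the \emph{responses} to $h$. They are the stationary points of
$$
\varphi\longmapsto\tfrac14q_h''(B,B)+q_h'(B,\varphi)+\tfrac12\cL(\varphi,\varphi).
$$
Denote the stationary value by $-\cS_z(h)$. Any response extends to a smooth family of responses for nearby $z$. Differentiating the stationary value along such a family gives, for every response $\varphi$,
\begin{equation}\label{eq:envelope}
-D_\alpha\cS_z(h)=\tfrac12q_h''(B,Z_\alpha)+q_h'(Z_\alpha,\varphi)-\tfrac12p(p-1)Q\int B^{p-2}Z_\alpha\varphi^2.
\end{equation}
Thus $\cS_z$ and $D_\alpha\cS_z$ are quadratic forms bounded in $\|\cdot\|_*$.

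The next lemma is a version of \cite[Section~6]{CM}; see also \cite{Br07,KMS,HJWXZ}. Its first part follows the argument of \cite{CM}. The dyadic estimate, in the spirit of \cite{Br07}, treats the degrees $d<a$ and $d=a$ together.

\begin{lemma}\label{lem:form}
Let $H$ be the leading term at a curvature point, of degree $d$, and fix $r>0$. As $\lambda\to0$ with $\zeta$ bounded, $\cS_z(\chi_rH)\asymp\kappa(\lambda)^2$. If $d<a$, there is a positive polynomial $K$ of degree at most $2d-2$, independent of $r$, with
$$
D_\alpha\cS_z(\chi_rH)=D_\alpha\big(\lambda^{2d}K(\xi/\lambda)\big)+o(\kappa^2).
$$
If $d=a$, then $D_0\cS_z(\chi_rH)=m\,\cS_z(\chi_rH)+o(\kappa^2)$ and $D_\alpha\cS_z(\chi_rH)=o(\kappa^2)$ for $\alpha\ge1$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a response to $h$. Then $-\cS_z(h)$ is the coefficient of $\sigma^2$ in the value of $\frac c2\int(R-(n-1)(n-2))\,d\mu$ on the metrics $(B+\sigma\varphi)^{4/m}e^{\sigma h}$ of the sphere. The round metric is critical for this functional. Decompose $h=T+\mathcal KX$ as a field of endomorphisms, where $T$ is transverse and trace-free on the sphere and $\mathcal K$ is the conformal Killing operator.

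The Hessian vanishes on Lie derivatives, and it does not couple $T$ to conformal variations. The total variation is stationary in the conformal directions, by the choice of $\varphi$. Only $T$ remains, and the second variation formula \cite[4.60]{Besse} gives
\begin{equation}\label{eq:TT}
\cS_z(h)=\frac c8\int_{\Sph^n}\big(|\nabla T|^2+2|T|^2\big)\ge C^{-1}\int_{\R^n}|T|^2\langle x\rangle^{-2}B^2\,dx.
\end{equation}
The last step is Hardy's inequality at the point at infinity.

We claim that $H$ has positive $L^2$ distance from the range of $\mathcal K$ on the annulus $1<|x|<2$. This range is closed by the trace-free Korn inequality \cite{Dain}. If $H=\mathcal KX$, then $X$ is a polynomial, since its third derivatives are linear combinations of second derivatives of $\mathcal KX$. Taking homogeneous parts, we have $H_{il}=\partial_iX_l+\partial_lX_i+2F\delta_{il}$ with $X,F$ of degrees $d+1,d$. The conditions $Hx=0$ and $\tr H=0$ give
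$$
d(d+1)X=|x|^2\nabla F-2dFx,\qquad|x|^2\Delta F+md(d-1)F=0.
$$
The operator $|x|^2\Delta$ has nonnegative eigenvalues on homogeneous polynomials. Hence $F=0$ and $H=0$, which proves the claim.

Take $h=\chi_rH$. By scaling, $\int_{\varrho<|x|<2\varrho}|T|^2\ge C^{-1}\varrho^{n+2d}$ whenever $2\varrho\le r$. Summing over dyadic $\varrho\ge\lambda$ in \eqref{eq:TT} gives $\cS_z(h)\ge C^{-1}\lambda^m\sum\varrho^{2d-m}\asymp\kappa^2$. The upper bound follows from $\|h\|_*\asymp\kappa$.

The form is invariant under similarities: $\cS_z(h)=\cS_{(1,0)}(h(\lambda\,\cdot+\xi))$. Polynomials of degree less than $a$ belong to the completion of the compactly supported tensors in $\|\cdot\|_*$. For $d<a$, the stated formula therefore holds with $K(\zeta)=\cS_{(1,0)}(H(\cdot+\zeta))$, and $K>0$ by the lower bound. A constant tensor is a limit of tensors $\mathcal K(\chi_\varrho X)$ with $X$ linear. It lies in the kernel of the nonnegative form $\cS$, so $\deg K\le2d-2$.

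For $d=a$, differentiate the invariance relation. In terms of the polarized form,
$$
D_\alpha\cS_z(h)=2\cS_z(h,\lambda\partial_\alpha h)\quad(\alpha\ge1),\qquad D_0\cS_z(h)=2\cS_z(h,(x-\xi)\cdot\nabla h).
$$
Both $\lambda\partial_\alpha h$ and $(x-\xi)\cdot\nabla h-ah$ have norm $O(\lambda^a)=o(\kappa)$.
\end{proof}

\section{The force on a bubble}\label{sec:force}

Fix distinct points $p_1,\ldots,p_k$ and a constant $L\ge1$. We consider parameters $z_j$ and a number $E\to0$ with
\begin{equation}\label{eq:range}
|\zeta_j|\le L,\qquad L^{-1}E\le\kappa_j(\lambda_j)^2\le LE.
\end{equation}
Constants in this section and the next may depend on the points and on $L$. Choose $r\le\min r_j$ so that the chart balls of radius $4r$ are disjoint, and put
$$
V_j=\chi_rB_{z_j},\qquad W=\sum_jV_j,\qquad\Psi_j=(\chi_{r_j}B_{z_j})^p,\qquad\beta_j=(2\lambda_j)^a.
$$
Unlike $V_j$, the density $\Psi_j$ does not depend on the other points. The difference $\Psi_j-V_j^p$ and its parameter derivatives are $O(\lambda_j^{a+2})$. Since $\|\chi_{2r}h\|_*\le C\kappa_j$, the bounds \eqref{eq:qbounds} give
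\begin{equation}\label{eq:approx}
\|PV_j-Q\Psi_j\|_{-1}+\|PD_\alpha V_j-QD_\alpha\Psi_j\|_{-1}\le CE^{1/2}.
\end{equation}
It follows that
\begin{equation}\label{eq:gram}
Q\ip{\Psi_j}{\Psi_j}=|\Sph^n|+o(1),\quad\ip{\Psi_j}{D_\alpha\Psi_j}=O(E^{1/2}),\quad
Q^2\ip{D_\alpha\Psi_j}{D_\beta\Psi_j}=\Gamma\delta_{\alpha\beta}+o(1).
\end{equation}
For $i\ne j$, the inner product of $\Psi_i$ or its derivatives with $\Psi_j$ or its derivatives is $O(\beta_i\beta_j)=O(E)$.

The leading force is
\begin{equation}\label{eq:F}
F_{j\alpha}=\begin{cases}
D_\alpha\cS_{z_j}(\chi_rH_j)&\text{at a curvature point},\\
m\omega\,(D_\alpha\beta_j)\sum_l\mathsf M_{jl}\beta_l&\text{at a mass point},
\end{cases}
\end{equation}
where the sum runs over the mass points. In both cases $F_{j\alpha}=O(E)$.

\begin{proposition}\label{prop:force}
There is $\eta_0>0$ with the following property. For every $\eps>0$ there is $C_\eps$ such that, for all small $E$,
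$$
\Big|\int fD_\alpha V_j+F_{j\alpha}\Big|\le\eps E+C_\eps\|f\|_{-1}^2,\qquad f=Pu-Qu^p,
$$
whenever $0\le u\in H^1$, $|u-W|_{p+1}\le\eta_0$, and $\ip{u^p-A_i^p\Psi_i}{D_\beta\Psi_i}=0$ for all $i,\beta$, with some $A_i\in(0,2]$.
\end{proposition}

\begin{proof}
Put $\varphi=u-W$ and $\mathcal N=u^p-W^p-pW^{p-1}\varphi$. We first show that
\begin{equation}\label{eq:phi}
\|\varphi\|\le C(E^{1/2}+\|f\|_{-1}).
\end{equation}
For small $E$, every $\psi\in H^1$ satisfies
$$
\|\psi\|\le C\|P\psi-pQW^{p-1}\psi\|_{-1}+C\sum_{i,\beta}\Big|\int\psi D_\beta\Psi_i\Big|.
$$
Otherwise there is a sequence with $\|\psi\|=1$ along which the right side tends to zero. Its weak limit at the scale of each bubble lies in the kernel of $\cL$ and is orthogonal to it. Then $\int W^{p-1}\psi^2\to0$, and so $\|\psi\|\to0$, a contradiction.

Apply this inequality to $\varphi$. The orthogonality hypothesis, $Pu=Qu^p+f$ and \eqref{eq:gram} give $\int\varphi D_\beta\Psi_i=O(E^{1/2}+\|f\|_{-1})$. Also $\|\mathcal N\|_{-1}\le C|\varphi|_{p+1}^{\min\{p,2\}}$. With \eqref{eq:approx}, this proves \eqref{eq:phi} for small $\eta_0$.

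Fix $j$ and $\alpha$, and drop them from the notation. Then
\begin{equation}\label{eq:three}
\int fDV=\int(PV-QV^p)DV+\int(PDV-pQV^{p-1}DV)\varphi-Q\int\mathcal NDV.
\end{equation}
The first term is $O(E)$ by \eqref{eq:qbounds} and \eqref{eq:cancel}, since cutoffs at a fixed radius cost $O(\lambda^m)$. The second is $O(E^{1/2}\|\varphi\|)$. The third is $O(|\varphi|_{p+1}^2)$, because $|DV|\le CV$. Hence $|\int fDV|\le C(E+\|f\|_{-1}^2)$.

If the proposition failed for some $\eps$, it would therefore fail along a sequence with $E\to0$ and $\|f\|_{-1}=o(E^{1/2})$. It suffices to prove that $\int fDV=-F+o(E)$ along a subsequence of any such sequence. By \eqref{eq:phi}, we may assume that $E^{-1/2}\varphi$ converges to some $\varphi_\infty$, weakly in $H^1$ and strongly in $L^2$.

We begin with the profile of $\varphi$ near $p_j$. Let $\delta\to0$ along the sequence, slowly enough that the limits used below for fixed $\delta$ remain valid, and put $h_\delta=\chi_\delta h$. For $\psi\in\dot H^1(\R^n)$, test the definition of $f$ with $\chi_\delta\psi$. Since $[\chi_{2\delta}h]=O(\delta^2)$, the bounds \eqref{eq:qbounds} give
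$$
\cL(\varphi,\chi_\delta\psi)=-q'_{h_\delta}(B,\psi)+o(E^{1/2})\|\psi\|.
$$
Here we used that the part of $\|h\|_*$ coming from $\delta\le|x|\le4\delta$ is $o(E^{1/2})$. It is $O(\delta^{d-a}\lambda^a)$ at a curvature point, where $\lambda^a=o(E^{1/2})$, and it is $O(\delta^{q-a}\lambda^a)$ at a mass point.

Moving $\chi_\delta$ from $\psi$ to $\varphi$ costs at most $C\delta^{-1}\|\varphi\|_{L^2(B_{2\delta})}\|\psi\|$. This is also $o(E^{1/2})\|\psi\|$, since $\varphi_\infty\in L^{p+1}$. Therefore
\begin{equation}\label{eq:profile}
\|\chi_\delta\varphi-\varphi_*\|=o(E^{1/2})\quad\text{for some response $\varphi_*$ to $h_\delta$}.
\end{equation}
Taylor's formula and the concentration of $B^{p-1}$ now give
\begin{equation}\label{eq:third}
\int\mathcal NDV=\tfrac12p(p-1)\int B^{p-2}Z\varphi_*^2+o(E).
\end{equation}

Suppose that $p_j$ is a curvature point. For fixed $\delta$, the region $|x|\ge\delta$ contributes $O(\lambda^m+\lambda^aE^{1/2})=o(E)$ to the first two terms of \eqref{eq:three}. By \eqref{eq:qbounds}, \eqref{eq:cancel} and \eqref{eq:profile}, these terms equal $\frac12q''_{h_\delta}(B,Z)+q'_{h_\delta}(Z,\varphi_*)+o(E)$. Thus \eqref{eq:envelope} gives $\int fDV=-D\cS_z(h_\delta)+o(E)$. Since $\|h_\delta-\chi_rH\|_*=o(\kappa)$, this is $-F+o(E)$.

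Suppose now that $p_j$ is a mass point. Then $\|h_\delta\|_*=o(E^{1/2})$, so $\varphi_*$ is within $o(E^{1/2})$ of the kernel of $\cL$. A product of three first spherical harmonics has integral zero. Hence \eqref{eq:third} is $o(E)$.

At each mass point put $\rr_l=G_l-\chi_r|x|^{-m}$, which belongs to $H^1(M)$ by Lemma~\ref{lem:mass}. Since $q>a$, dominated convergence gives, in $H^{-1}$,
\begin{equation}\label{eq:far}
PV_l-QV_l^p=-\beta_lP\rr_l+o(\beta_l),\qquad
PDV-pQV^{p-1}DV=-(D\beta_j)P\rr_j+o(\beta_j).
\end{equation}
At a curvature point, $E^{-1/2}(PV_l-QV_l^p)$ is bounded in $H^{-1}$ and tends to zero away from $p_l$. Likewise $E^{-1/2}(u^p-W^p)$ is bounded in $H^{-1}$ and tends to zero away from the points. Both therefore tend weakly to zero. Passing to the limit in the equation for $\varphi$, we find that $E^{-1/2}(\varphi-\sum_l\beta_l\rr_l)\rightharpoonup0$, where the sum runs over the mass points. The second term in \eqref{eq:three} is thus
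$$
-(D\beta_j)\sum_l\beta_l\int\rr_lP\rr_j+o(E).
$$
For $l\ne j$, Green's formula gives $\int\rr_lP\rr_j=\int G_lP\rr_j=m\omega G_l(p_j)$.

For the first term in \eqref{eq:three}, replace $\gamma$ by $\gamma_\varrho=\exp((1-\chi_\varrho)h)$. By \eqref{eq:qbounds} and \eqref{eq:cancel}, this changes the term by $O(\varrho^{2q-m}\lambda^m)$. The new metric is flat near the origin, so for fixed $\varrho$ the new term is
$$
\beta_j(D\beta_j)\int_{x\ne0}\chi_r|x|^{-m}P_{\gamma_\varrho}(\chi_r|x|^{-m})+o(E).
$$
By \eqref{eq:means}, the region $|x|<2\varrho$ contributes an amount that tends to zero with $\varrho$. Outside it, $P_{\gamma_\varrho}(\chi_r|x|^{-m})=-P\rr_j$. Adding the contribution of $l=j$ to the second term, we see that the total coefficient of $\beta_jD\beta_j$ is
$$
-\lim_{\varrho\to0}\int_{M\setminus B_\varrho}G_jP\rr_j
=-\lim_{\varrho\to0}\omega\big(\varrho\,\bar\rr_j'(\varrho)+m\bar\rr_j(\varrho)\big)=-m\omega\mathfrak a_j.
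$$
Here we used Green's formula, \eqref{eq:chart} and Lemma~\ref{lem:mass}. Hence $\int fDV=-F+o(E)$ in this case as well.
\end{proof}

\section{The equations for the bubble parameters}\label{sec:mod}

Let $\eta_*=1/(a+2)$. We consider a solution of \eqref{eq:flow}, together with continuous amplitudes $A_j(s)$ and parameters $z_j(s)$, $j\le k$, that satisfy
\begin{equation}\label{eq:orth}
\ip{u^p-A_j^p\Psi_j}{\Psi_j}=0,\qquad\ip{u^p-A_j^p\Psi_j}{D_\alpha\Psi_j}=0.
\end{equation}
The equations for one bubble do not involve the parameters of the others. Put
$$
\mu_j=A_j^{p-1},\qquad\Theta=u^p-\sum_{j\le k}A_j^p\Psi_j,\qquad W_A=\sum_{j\le k}A_jV_j,
$$
and write $\dot z_j=(\dot\lambda_j,\dot\xi_j)/\lambda_j$. We assume that \eqref{eq:range} holds with $E=1/|s|$, and that
\begin{equation}\label{eq:adm}
L^{-1}\le\mu_j\le1+\eta_*,\qquad\|f\|_{-1}\le L.
\end{equation}
The symbol $o(1)$ denotes a quantity that tends to zero as $s\to-\infty$, uniformly under these assumptions.

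\begin{proposition}\label{prop:mod}
There are $\theta_0,c_0>0$ such that the following holds if $\|\Theta\|_{-1}\le\theta_0$ and $|s|$ is large. The equations \eqref{eq:orth} have an invertible Jacobian in $(A_j,z_j)$, and
\begin{gather}
|u-W_A|_{p+1}+\max_j|\dot\mu_j-\nu(\mu_j-1)|+|\dot z|\le C\|\Theta\|_{-1}^{1/(p+1)}+o(1),\label{eq:fast}\\
\frac d{ds}\|\Theta\|_{-1}^2\le-c_0\|\Theta\|_{-1}^2+o(1).\label{eq:decay}
\end{gather}
Put $b_0=Q/\Gamma$. For every $\eps>0$ there are $\eta>0$ and $C_\eps$ such that, for large $|s|$,
\begin{equation}\label{eq:slow}
|\dot z-b_0F|\le\frac\eps{|s|}+C_\eps\|f\|_{-1}^2\qquad\text{whenever }\ \|\Theta\|_{-1}+\max_j|\mu_j-1|\le\eta.
\end{equation}
\end{proposition}

\begin{proof}
The function $u=P^{-1}(Qu^p+f)$ is bounded in $H^1$. Since $W_A^p=\sum A_j^p\Psi_j+o(1)$ in $H^{-1}$,
\begin{equation}\label{eq:X}
|u-W_A|_{p+1}^{p+1}\le X:=\int(u^p-W_A^p)(u-W_A)=\int\Theta(u-W_A)+o(1)\le C\|\Theta\|_{-1}+o(1).
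\end{equation}
Differentiate \eqref{eq:orth} in the parameters. The second derivatives of $\Psi_j$ are bounded in $H^{-1}$, and their inner products with $u^p-A_j^p\Psi_j$ are $O(\|\Theta\|_{-1})+o(1)$. By \eqref{eq:gram}, the Jacobian is invertible. In particular the parameters are $C^1$, and their velocities are $O(\|f\|_{-1})$.

Differentiating \eqref{eq:orth} in $s$ and using \eqref{eq:approx}, we get
\begin{align}
|\Sph^n|\frac d{ds}A_j^p&=-\int fV_j+o(1),\notag\\
b_0^{-1}A_j^p\dot z_{j\alpha}&=-\int fD_\alpha V_j+O(E^{1/2}\|f\|_{-1})+\big(O(\|\Theta\|_{-1})+o(1)\big)|\dot z_j|.\label{eq:zdot}
\end{align}
Move $P$ onto the test functions and replace $u$ by $W_A$. Up to an error $C|u-W_A|_{p+1}+o(1)$, this gives $\int fV_j=Q|\Sph^n|(A_j-A_j^p)$ and $\int fD_\alpha V_j=0$. Since $\nu=Q(p-1)/p$, estimate \eqref{eq:fast} follows. Estimate \eqref{eq:slow} follows from \eqref{eq:zdot}, Proposition~\ref{prop:force} and Young's inequality, because \eqref{eq:X} makes $|u-W|_{p+1}$ small when $\eta$ is small.

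It remains to prove \eqref{eq:decay}. By \eqref{eq:orth}, the inner products of $\Theta$ with $\Psi_j$ and $D_\alpha\Psi_j$ are $o(1)$. By \eqref{eq:approx}, also $\int\Theta W_A=o(1)$. Hence
\begin{equation}\label{eq:dTheta}
\frac12\frac d{ds}\|\Theta\|_{-1}^2=-X+Q\|\Theta\|_{-1}^2+o(1).
\end{equation}
Let $\psi=P^{-1}\Theta$, so that $\|\psi\|=\|\Theta\|_{-1}$. Along any sequence with $s\to-\infty$, the weak limits of $\psi$ at the scales of the bubbles are orthogonal to $B$ and the $Z_\alpha$. The sum of their energies is at most $\liminf\|\psi\|^2$. Therefore \eqref{eq:gap} and $\mu_j\le1+\eta_*$ give
$$
pQ\int W_A^{p-1}\psi^2\le\frac{a+1}{a+2}\|\psi\|^2+o(1).
$$
Put $\mathcal V=p\int_0^1(W_A+\sigma(u-W_A))^{p-1}d\sigma$. By \eqref{eq:X}, $\mathcal V-pW_A^{p-1}$ is small in $L^{n/2}$ if $\theta_0$ is small. Thus $Q\int\mathcal V\psi^2\le\vartheta\|\psi\|^2+o(1)$ for a fixed $\vartheta<1$. Since $X=\int\mathcal V(u-W_A)^2$, we obtain
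$$
\|\psi\|^2=\int\mathcal V(u-W_A)\psi+o(1)\le\frac\vartheta{2Q}X+\frac12\|\psi\|^2+o(1).
$$
So $X\ge Q\vartheta^{-1}\|\Theta\|_{-1}^2-o(1)$, and \eqref{eq:dTheta} gives \eqref{eq:decay}.
\end{proof}

\section{The finite-dimensional shooting problem}\label{sec:shoot}

If $\Lambda$ is finite, list it as $p_1,\ldots,p_{k_0}$. Otherwise choose a dense sequence of distinct points $p_1,p_2,\ldots$ in $\Lambda$ and put $k_0=3$.

\subsection{Centers and widths}

Define
$$
y_j=\log\big(|s|\kappa_j(\lambda_j)^2\big),\qquad
N_j(\zeta)=\begin{cases}K_j(\zeta)(1+|\zeta|^2)^{-d_j},&d_j<a,\\(1+|\zeta|^2)^{-1},&d_j\ge a.\end{cases}
$$
By Lemma~\ref{lem:form}, $N_j$ is positive and tends to zero at infinity. Let $\zeta_j^*$ be a maximum point. By Sard's theorem, we can fix $0<e_j<e_j'<N_j(\zeta_j^*)$ so that $[e_j,e_j']$ contains no critical value of $N_j$. The set $\{N_j\ge e_j\}$ is compact. We use the maximum norm for $y=(y_j)$.

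\begin{lemma}\label{lem:slow}
Fix $k\ge k_0$ and $Y'\ge0$. There is $Y>Y'+1$ such that, for every $\eps'>0$, the following holds with some $\sigma>0$. Let $z_1,\ldots,z_k$ be $C^1$ paths on $[s',s'']$, with $s''$ sufficiently negative, $|y|\le Y$ and $N_j(\zeta_j)\ge e_j$. Suppose that on every subinterval $I$
\begin{equation}\label{eq:pseudo}
\int_I|\dot z-b_0F|\,ds\le\sigma\Big(1+\int_I\frac{ds}{|s|}\Big).
\end{equation}
\begin{enumerate}[label=(\roman*)]
\item If $|y(s'')|\le Y'$, then $|y|\le Y-1$ on $[s',s'']$.
\item Across any subinterval on which $N_j(\zeta_j)\le e_j'$, the function $N_j(\zeta_j)$ decreases by at most $\eps'$.
\end{enumerate}
\end{lemma}

\begin{proof}
We compute derivatives along the model system $\dot z=b_0F$ in the time $\tau=-\log|s|$, and denote them by a prime. We omit terms that are $o(1)$ for fixed $Y$.

Suppose that $d=d_j<a$, and put $\varrho^2=\lambda^2+|\xi|^2$. By Lemma~\ref{lem:form}, the velocity of $(\lambda,\xi)$ is $b_0|s|\lambda^2$ times the Euclidean gradient of $\varrho^{2d}N_j$. Since $N_j(\xi/\lambda)$ is homogeneous of degree zero, $\tilde y_j=\log(|s|\varrho^{2d})$ satisfies
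$$
\tilde y_j'=-1+\frac{4d^2b_0K_j(\zeta)}{1+|\zeta|^2}e^{y_j},\qquad
N_j'\ge b_0e^{\tilde y_j}|\nabla_\zeta N_j|^2.
$$
The difference $\tilde y_j-y_j$ is bounded independently of $Y$. If $d_j=a$, put $\tilde y_j=y_j$. Lemma~\ref{lem:form} then gives $\tilde y_j'=-1+be^{y_j}$, where $b$ lies between two positive constants.

At the mass points, \eqref{eq:F} gives $y_j'=\partial\Phi/\partial y_j$, where
$$
\Phi=-\sum_jy_j+b_1\sum_{j,l}\mathsf M_{jl}e^{(y_j+y_l)/2},\qquad b_1>0,
$$
and both sums run over the mass points. The function $\Phi$ is convex. Outside the round class it tends to $+\infty$ at infinity, because $\mathsf M_{jj}>0$. On the round sphere all $k\ge3$ points are mass points, and
$$
\Phi=\sum_{j<l}\Big(-\frac{y_j+y_l}{k-1}+2b_1\mathsf M_{jl}e^{(y_j+y_l)/2}\Big).
$$
The sums $y_j+y_l$ determine $y$, so $\Phi$ again tends to $+\infty$. By convexity, $\Phi'=|\nabla\Phi|^2$ is bounded away from zero outside a sublevel set.

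Whenever $d_j\ge a$ we have $\zeta_j'=-\zeta_j(\log\lambda_j)'$, and $(\log\lambda_j)'$ has a positive lower bound depending on $Y$. Thus in all cases $N_j'\ge c(Y)>0$ on $\{e_j\le N_j\le e_j'\}$. On a subinterval of $\tau$-length $\ell$ spent in this set, \eqref{eq:pseudo} shows that $N_j$ changes by at least $c(Y)\ell-C(Y)\sigma(1+\ell)$. This proves (ii) for small $\sigma$.

Let $\mathfrak b$ be one of the functions $\Phi$, $\tilde y_j$ and $-\tilde y_j$. There are $\mathfrak b_*$ and $c_1>0$, independent of $Y$, such that $\mathfrak b'\ge c_1$ when $\mathfrak b\ge\mathfrak b_*$. As before, $\mathfrak b$ cannot decrease by more than $1$ across an interval on which $\mathfrak b\ge\mathfrak b_*$, provided $\sigma$ is small. Hence $\mathfrak b\le\max\{\mathfrak b_*,\mathfrak b(s'')\}+1$ throughout. These inequalities bound $|y|$ in terms of $Y'$ alone. Taking $Y$ larger than this bound plus one proves (i).
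\end{proof}

\subsection{The stages}

We shall choose times $T_{k_0}>T_{k_0+1}>\cdots$. \emph{Stage $k$} is the interval $[T_{k+1},T_k]$, during which the bubbles $1,\ldots,k$ are present. For finite $\Lambda$ there is only the stage $k_0$, and it extends to $-\infty$. For $j\le k_0$ put $T_j=T_{k_0}$ and $\eps_j=1$. For $j>k_0$ the number $\eps_j\in(0,1)$ is chosen below. The reference amplitudes
$$
\mu_j^*(s)=1-(1-\eps_j)e^{\nu(s-T_j)},\qquad s\le T_j,
$$
solve $\dot\mu=\nu(\mu-1)$ and end at the value $\eps_j$. During stage $k$ we impose \eqref{eq:orth} and
\begin{equation}\label{eq:tube}
|\mu_j-\mu_j^*|<\eta_*\eps_j,\qquad|y_j|<Y_k,\qquad N_j(\zeta_j)>e_j\quad(j\le k),\qquad\|\Theta_k\|_{-1}<\theta_k,
\end{equation}
where $\Theta_k$ is the remainder formed with $k$ bubbles.

The Sobolev inequality gives $\|\Psi_j\|_{-1}\le C_0$ for all $j$. Each stage will have length at least two, and each $\theta_k$ will be at most one. Thus \eqref{eq:tube} and Lemma~\ref{lem:H1} bound $\|f\|_{-1}$ during stage $k$ by a constant that depends only on $k$. We enlarge this constant so that it also covers the first two units of time for the initial data \eqref{eq:initial} with $k$ bubbles.

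The constants of stage $k$ are chosen after those of stage $k-1$, in the following order. Conditions that refer to stage $k-1$ are omitted when $k=k_0$.
\begin{enumerate}
\item If $k>k_0$, choose $\eps_k$ with $C_0(2\eps_k)^{p/(p-1)}\le\theta_{k-1}/8$.
\item Take $Y_k$ and $\sigma_k$ from Lemma~\ref{lem:slow}, with $Y'=Y_{k-1}$ (or $Y'=0$ if $k=k_0$) and $\eps'=2^{-k-1}\min_{j\le k}(e_j'-e_j)$. This fixes the constant $L$ in \eqref{eq:range} and \eqref{eq:adm}.
\item Take $\eta$ and $C_\eps$ from \eqref{eq:slow} with $\eps=\sigma_k$. Decrease $\eta$ so that, for large $|s|$, the values of $\cJ$ at any two states satisfying the hypothesis of \eqref{eq:slow} differ by at most $\sigma_k/(3C_\eps)$. This is possible by \eqref{eq:X}, since $\cJ(W)$ converges as $s\to-\infty$. Choose $\ell_k\ge1$ with $e^{-\nu\ell_k}\le\eta/4$.
\item Choose $\delta_k>0$ smaller than $\nu\eta/4$, $\sigma_k/(3\ell_k)$, $\frac12\nu\eta_*\min_{j\le k}\eps_j$ and $\delta_*/k$. Here $\delta_*$ is a fixed number, small compared with $\eps_0^{1/(p+1)}$ and with $|\Sph^n|^{1/(p+1)}$.
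\item Choose $\theta_k\le\min\{1,\theta_0,\eta/2,\theta_{k-1}/8\}$, and then $T_k\le T_{k-1}-2$, so that the following hold for $s\le T_k$. All the preceding estimates apply. The right side of \eqref{eq:fast} is at most $\delta_k$. The $o(1)$ term in \eqref{eq:decay} is at most $c_0\theta_k^2/8$, and $\ell_kb_0|F|\le\sigma_k/3$. Finally, $\lambda_j^{1/2}\le r/4$ for the cutoff radius $r$ of this stage, and $W_A\le1$ outside the $1/k$-neighborhood of $\Lambda$.
\end{enumerate}

\begin{proposition}\label{prop:shoot}
Let $K\ge k_0$, with $K=k_0$ if $\Lambda$ is finite. For every sufficiently negative $s_0$, there is a solution of \eqref{eq:flow} on $[s_0,T_{k_0}]$ that satisfies \eqref{eq:tube} in the stages $K,\ldots,k_0$. Here stage $K$ is understood to be $[s_0,T_K]$.
\end{proposition}

\begin{proof}
Let $w=(\mu_j^0,y_j^0)_{j\le K}$ range over the open box $|\mu_j^0-\mu_j^*(s_0)|<2\eta_*\eps_j$, $|y_j^0|<Y_K+1$. It determines amplitudes $A_j$ and widths $\lambda_j$ at time $s_0$. With $\xi_j=\lambda_j\zeta_j^*$, we take
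\begin{equation}\label{eq:initial}
u(s_0)=\Big(\sum_{j\le K}A_j^p\Psi_j+|s_0|^{-1}\Big)^{1/p}.
\end{equation}
This function is smooth and positive, and its $H^1$ norm is bounded in terms of $K$. By the implicit function theorem, \eqref{eq:orth} has a solution at time $s_0$ that is continuous in $w$, with $(\mu_j,y_j,\zeta_j)=(\mu_j^0,y_j^0,\zeta_j^*)+o(1)$ and $\Theta_K=o(1)$ as $s_0\to-\infty$.

Let $\mathcal O$ be the set of $(w,s_1)$ with $s_1\in[s_0,T_{k_0}]$ such that the solution and its parameters continue up to time $s_1$ and satisfy \eqref{eq:tube} there. The parameters of bubble $j$ are followed only until $T_j$. By \eqref{eq:contraction}, Lemma~\ref{lem:compact} and the invertibility in Proposition~\ref{prop:mod}, the set $\mathcal O$ is relatively open and the map
$$
\mathcal T(w,s_1)=\Big((\mu_j-\mu_j^*,\ y_j)\big(\min\{s_1,T_j\}\big)\Big)_{j\le K}\in\R^{2K}
$$
is continuous on it. At $s_1=s_0$ this map is uniformly close to a translation, so its degree at zero is one. We show that the zero set of $\mathcal T$ is a compact subset of $\mathcal O$. Homotopy invariance of the degree then gives a zero with $s_1=T_{k_0}$, which proves the proposition.

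Consider a limit $(w,s_1)$ of zeros. The velocities of the parameters are bounded, and $\|u^p\|_{-1}$ is bounded below. The limiting solution therefore exists on $[s_0,s_1]$, its parameters satisfy the non-strict form of \eqref{eq:tube}, and the terminal conditions $\mathcal T=0$ hold. In particular $w$ lies in the open box. We must show that all the inequalities in \eqref{eq:tube} are strict. Let $s_k^+=\min\{s_1,T_k\}$ be the last time considered in stage $k$.

\emph{The remainder.} At the start of stage $K$ we have $\|\Theta_K\|_{-1}\le\theta_K/4$. At the start of any other stage $k$,
$$
\|\Theta_k\|_{-1}\le\|\Theta_{k+1}\|_{-1}+C_0A_{k+1}^p\le\theta_k/4,
$$
because $\mu_{k+1}(T_{k+1})=\eps_{k+1}$. By \eqref{eq:decay}, $\|\Theta_k\|_{-1}\le\theta_k/2$ during the whole stage.

\emph{The amplitudes.} The function $x_j=\mu_j-\mu_j^*$ vanishes at $\min\{s_1,T_j\}$, and $|\dot x_j-\nu x_j|\le\delta_k$ in stage $k$. Integration backward in time gives $|x_j|\le\eta_*\eps_j/2$. The same integration within stage $k$ gives
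$$
|\mu_j(s)-1|\le e^{-\nu(s_k^+-s)}+\delta_k/\nu.
$$

\emph{The widths.} The last estimate shows that \eqref{eq:slow} applies on the part of stage $k$ where $s\le s_k^+-\ell_k$. On this part, \eqref{eq:J} and the choice of $\eta$ give $C_\eps\int\|f\|_{-1}^2\,ds\le\sigma_k/3$. The rest of the stage has length at most $\ell_k$. There $\int|\dot z|\,ds\le\sigma_k/3$ by \eqref{eq:fast}, and $\int b_0|F|\,ds\le\sigma_k/3$. Hence \eqref{eq:pseudo} holds throughout the stage.

If $s_k^+=s_1$, then $y(s_k^+)=0$. Otherwise $y_k(T_k)=0$, and the conditions of stage $k-1$ bound the other components by $Y_{k-1}$. Lemma~\ref{lem:slow}(i) gives $|y|\le Y_k-1$ in stage $k$.

\emph{The centers.} Initially $N_j(\zeta_j)>e_j'$. If this quantity reached $e_j$, it would first have to descend through the whole interval $[e_j,e_j']$. By Lemma~\ref{lem:slow}(ii), its total loss during such a descent is at most $\sum_k2^{-k-1}(e_j'-e_j)<e_j'-e_j$. This is impossible.

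If $s_1=T_k$ for some $k>k_0$, the conditions of stage $k-1$ at this single time follow from the terminal conditions and the estimates above. Thus $(w,s_1)\in\mathcal O$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:shoot} with $s_0\to-\infty$, and also with $K\to\infty$ if $\Lambda$ is infinite. A compact time interval meets only finitely many stages. On such an interval the widths are bounded below, so $W_A$ is bounded, uniformly along the sequence. Moreover $|u-W_A|_{p+1}\le\delta_*$. Lemma~\ref{lem:eps}, with a small radius, bounds $u$ uniformly. The volume is bounded below because of the first bubble.

By Lemma~\ref{lem:compact}, a subsequence converges smoothly to a positive solution on $(-\infty,T_{k_0}]$. The parameters converge as well, and they satisfy \eqref{eq:orth} and the non-strict form of \eqref{eq:tube}. We have obtained an ancient Yamabe flow.

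Near a point outside $\Lambda$, the function $W_A$ stays bounded as $s\to-\infty$. Lemma~\ref{lem:eps} shows that $u$ stays bounded there too. For each $j$, we have $\mu_j\ge1/2$ at all sufficiently negative times, and $\lambda_j\to0$. A fixed amount of the volume $\int u^{p+1}$ then lies in a ball about $p_j$ whose radius tends to zero. Thus $p_j$ belongs to the backward blow-up set. This set is closed, so it equals $\Lambda$.

If $\Lambda$ is finite, \eqref{eq:decay} holds for all $s\le T_{k_0}$ and gives $\Theta\to0$ as $s\to-\infty$. Then \eqref{eq:fast} gives $\mu_j\to1$ and $|u-W|_{p+1}\to0$. The bounds on $\zeta_j$ and $y_j$, together with $|s|=\nu^{-1}\log|t|$, give the stated centers and widths. If $\Lambda$ is infinite, then $\delta_k\to0$, so that $|u-W_A|_{p+1}\to0$ and $\mu_j\to1$ for each fixed $j$.

It remains to show that the solution is of Type~II. Suppose that $\hat g=u^{4/m}g$ has bounded curvature as $s\to-\infty$. If $\Lambda$ is a single point, then $(M,[g])$ is not the round sphere, and the volume of $\hat g$ tends to $|\Sph^n|$. Gursky's theorem \cite{Gursky} states that, outside the round class, conformal metrics with fixed volume and curvature bounded in $L^{q'}$, $q'>n/2$, have uniformly bounded conformal factors. This contradicts the blow-up of $u$.

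If $\Lambda$ has at least two points, let $\psi=\chi_{\sqrt{\lambda_1}}$ in the chart at $p_1$. The $\hat g$-volumes of $\{\psi=1\}$ and $\{\psi=0\}$ are bounded below, because of the first two bubbles. The volume of $\{0<\psi<1\}$ tends to zero. By H\"older's inequality, so does
$$
\int|\nabla\psi|_{\hat g}^2\,d\mu_{\hat g}=\int|\nabla\psi|_g^2u^2\,d\mu_g.
$$
Since $Y(M,[g])>0$ and the scalar curvature is bounded, the metrics $\hat g$ satisfy a uniform Sobolev inequality. Their unit balls therefore have volume bounded below. These balls also satisfy a uniform Poincar\'e inequality \cite{Buser}. It follows that the mean of $\psi$ over every unit ball is within $o(1)$ of $0$ or of $1$. By connectedness, the same alternative holds for all balls. Summing the Poincar\'e inequality over a cover of bounded multiplicity now shows that one of $\{\psi=1\}$ and $\{\psi=0\}$ has volume $o(1)$. This contradiction completes the proof.
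\end{proof}

{\small
\begin{thebibliography}{99}
\bibitem{Besse} A.~L.~Besse, \emph{Einstein manifolds}, Springer, 1987.
\bibitem{Br05} S.~Brendle, Convergence of the Yamabe flow for arbitrary initial energy, \emph{J. Differential Geom.} 69 (2005).
\bibitem{Br07} S.~Brendle, Convergence of the Yamabe flow in dimension 6 and higher, \emph{Invent. Math.} 170 (2007).
\bibitem{Br08} S.~Brendle, Blow-up phenomena for the Yamabe equation, \emph{J. Amer. Math. Soc.} 21 (2008).
\bibitem{BM} S.~Brendle and F.~C.~Marques, Blow-up phenomena for the Yamabe equation II, \emph{J. Differential Geom.} 81 (2009).
\bibitem{Brezis} H.~Brezis, Monotonicity methods in Hilbert spaces and some applications to nonlinear partial differential equations, in \emph{Contributions to nonlinear functional analysis}, Academic Press, 1971.
\bibitem{Buser} P.~Buser, A note on the isoperimetric constant, \emph{Ann. Sci. \'Ecole Norm. Sup.} 15 (1982).
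\bibitem{CKM} Haixia Chen, S.~Kim and M.~Musso, Symmetry breaking and moduli for ancient Yamabe flows on the sphere, arXiv:2606.22355.
\bibitem{CM} Hongyu Chen and L.~Ma, Complete conformal metrics of constant positive scalar curvature with prescribed isolated singularities, arXiv:2610.31058.
\bibitem{CMflow} Hongyu Chen and L.~Ma, A sharp convergence criterion for a Yamabe-type flow, arXiv:2611.36833.
\bibitem{Chow} B.~Chow, The Yamabe flow on locally conformally flat manifolds with positive Ricci curvature, \emph{Comm. Pure Appl. Math.} 45 (1992).
\bibitem{CMM} R.~C\^ote, Y.~Martel and F.~Merle, Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations, \emph{Rev. Mat. Iberoam.} 27 (2011).
\bibitem{Dain} S.~Dain, Generalized Korn's inequality and conformal Killing vectors, \emph{Calc. Var. Partial Differential Equations} 25 (2006).
\bibitem{DPKS} P.~Daskalopoulos, M.~del Pino, J.~King and N.~Sesum, Type I ancient compact solut, of the Yamabe flow, \emph{Nonlinear Anal.} 137 (2016).
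\bibitem{DPS} P.~Daskalopoulos, M.~del Pino and N.~Sesum, Type II ancient compact solutions to the Yamabe flow, \emph{J. Reine Angew. Math.} 738 (2018).
\bibitem{DHS} P.~Daskalopoulos, R.~Hamilton and N.~Sesum, Classification of ancient compact solutions to the Ricci flow on surfaces, \emph{J. Differential Geom.} 91 (2012).
\bibitem{Gursky} M.~J.~Gursky, Compactness of conformal metrics with integral bounds on curvature, \emph{Duke Math. J.} 72 (1993).
\bibitem{HJWXZ} Z.-C.~Han, Q.~Jiang, H.-Y.~Wang, J.~Xiong and L.~Zhang, Isolated singularities of solutions to the Yamabe equation in higher dimensions I, arXiv:2609.28323.
\bibitem{KMS} M.~A.~Khuri, F.~C.~Marques and R.~M.~Schoen, A compactness theorem for the Yamabe problem, \emph{J. Differential Geom.} 81 (2009).
\bibitem{KWW} M.~Khuri, Jian Wang and Jinmin Wang, Riemannian positive mass theorem in all dimensions in the presence of low-codimension singularities, arXiv:2606.23529.
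\bibitem{KM} S.~Kim and M.~Musso, Infinite-time blowing-up solutions to small perturbations of the Yamabe flow, \emph{Adv. Math.} 443 (2024).
\bibitem{LP} J.~M.~Lee and T.~H.~Parker, The Yamabe problem, \emph{Bull. Amer. Math. Soc.} 17 (1987).
\bibitem{SY} R.~Schoen and S.-T.~Yau, On the proof of the positive mass conjecture in general relativity, \emph{Comm. Math. Phys.} 65 (1979).
\bibitem{SS} H.~Schwetlick and M.~Struwe, Convergence of the Yamabe flow for ``large'' energies, \emph{J. Reine Angew. Math.} 562 (2003).
\bibitem{Witten} E.~Witten, A new proof of the positive energy theorem, \emph{Comm. Math. Phys.} 80 (1981).
\bibitem{Ye} R.~Ye, Global existence and convergence of Yamabe flow, \emph{J. Differential Geom.} 39 (1994).
\end{thebibliography}
}
\end{document}
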